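\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\p}{\partial}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Ii}{{\mathcal I}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Ss}{{\mathcal S}}
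\newcommand{\Xx}{{\mathcal X}}
\newcommand{\id}{{\rm id}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\NI}{\noindent}

\begin{document}

\title{Smoothing topological symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A manifold is topological symplectic if its transition functions are locally $C^0$-limits of symplectic maps. We show that every closed $4$-manifold of this kind has a smooth structure, and that the resulting smooth manifold is almost complex. Further, two closed symplectic $4$-manifolds that are symplectically homeomorphic are diffeomorphic up to connected sum with a homotopy sphere. The main step identifies McDuff's enlarged Hamiltonian group of a surface, up to homotopy, with a space of copies of the prequantum circle bundle in its symplectization. Immersed copies of such a bundle then replace tangent frames, which a homeomorphism cannot transport. We do not know whether the smooth manifold carries a symplectic form.
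\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the problem}

A homeomorphism between open subsets of symplectic manifolds is called {\bf symplectic} if near each point it is a uniform limit of symplectic embeddings. By the Eliashberg--Gromov theorem, a diffeomorphism with this property is symplectic in the usual sense. A {\bf topological symplectic manifold} is a manifold with an atlas whose transition functions are symplectic homeomorphisms. We take all closed manifolds to be connected.

Although each transition function has smooth approximations, these satisfy the cocycle condition only up to a small error in the $C^0$-norm, and their derivatives are under no control. Hence the first question to ask is:
\begin{quote}{\it
does a topological symplectic manifold have a smooth structure, and if so is it almost complex?}
\end{quote}
Dimension four is of particular interest, since here smoothability cannot be decided from the topological tangent bundle. There is a corresponding uniqueness question:
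\begin{quote}{\it
how much of the smooth topology of a symplectic manifold is preserved by symplectic homeomorphisms?}
\end{quote}

The closest earlier work is that of Cristofaro-Gardiner and Zhang~\cite{CZ}. They prove that a topological symplectic $4$-manifold has a canonical bi-Lipschitz structure, and deduce examples of nonexistence and nonuniqueness from Donaldson--Sullivan~\cite{DS}. Their argument uses only that the transition functions are limits of bi-Lipschitz maps. To our knowledge it is open whether bi-Lipschitz $4$-manifolds can be smoothed. By using the symplectic form we answer the first question in dimension four.

\begin{theorem}\label{thm:main}
Every closed topological symplectic $4$-manifold is homeomorphic to a smooth almost complex manifold.
\end{theorem}

Thus all the restrictions on the topology of smooth $4$-manifolds, such as the theorems of Rochlin and Furuta, hold for topological symplectic ones, and the Kirby--Siebenmann invariant vanishes. The almost complex structure imposes further restrictions. For example it rules out $S^4$, the first case of Hofer's question about spheres~\cite[Problem~41]{MS}. For atlases that are both symplectic and Lipschitz, spheres of dimension at least four were excluded by Joksimovi\'c~\cite{J}.

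Our answer to the second question is complete up to a homotopy sphere.

\begin{theorem}\label{thm:uniq}
Let $h:X\to X'$ be a symplectic homeomorphism between closed symplectic $4$-manifolds. On the complement of any open ball, $h$ is a uniform limit of smooth embeddings. Hence $X'$ is diffeomorphic to $X\#S$ for some homotopy $4$-sphere $S$. Moreover $h^*c_1(X')=c_1(X)$ in $H^2(X;\Z)$.
\end{theorem}

Both theorems are proved in \S\ref{ss:proofs}. The rest of this introduction describes the two ingredients.

\subsection{Markings and the enlarged Hamiltonian group}\label{ss:mark}

In \cite{M2} McDuff extends the flux homomorphism from the identity component to the whole symplectomorphism group, after dividing its target by the periods. Her idea is to dispense with the path that occurs in the definition of flux. Instead she fixes a marking of the manifold, in the integral case a prequantum connection, and measures how a symplectomorphism displaces it. This gives a crossed homomorphism, whose kernel is the enlarged Hamiltonian group. Questions about reducing structural groups then become questions about the space of markings.

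We recall the case of surfaces, where an extension of flux was first found by Kotschick--Morita~\cite{KM}. Let $\Si$ be a closed oriented hyperbolic surface of genus $g$. Let $P\to\Si$ be its unit tangent bundle, with structural group $S^1=\R/\Z$ and Levi-Civita connection form $\al$. Then $d\al$ is the pullback of an area form $\sigma$ of total area $k:=2g-2$, so that $P$ is a prequantum bundle. Denote by $\Gg$ the group of bundle automorphisms of $P$ that cover symplectomorphisms of $\Si$. The extended flux is induced by the crossed homomorphism
\begin{equation}\label{eq:flux}
\Gg\to\{\mbox{closed $1$-forms on }\Si\},\qquad u\mapsto u^*\al-\al .
\end{equation}
If $\Gg_\al$ is its kernel, then $\Gg_\al/S^1$ is the enlarged Hamiltonian group $\Ham^{s\Z}(\Si)$. It follows from \cite[\S4.1]{M2} that $\Gg_\al\to\Gg$ is a homotopy equivalence.

The next result says that this remains true when $P$ is allowed to move in its symplectization, which we give the form $\om=d(r\al)$. Let $\Ga$ be a finite group of orientation preserving isometries of $\Si$. Then $\Ga\subset\Gg_\al$, and we write $\Gg_\al^\Ga$ for its centralizer.

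\begin{theorem}\label{thm:shell}
For $0<a<1<b$ let $\Ee^\Ga$ be the space of $\Ga$-equivariant embeddings $f:P\to(a,b)\times P$ that are homologous to $\{1\}\times P$ and satisfy $f^*\om=d\al$. Then the map $\Gg_\al^\Ga\to\Ee^\Ga$, $u\mapsto(1,u)$, is a weak homotopy equivalence.
\end{theorem}

This is proved in \S\ref{sec:shell}. We apply it to the Klein quartic, for which $Y:=P/\Ga$ is a homology sphere and $\Ee^\Ga\simeq S^1$.

Our treatment of the derivative resembles McDuff's treatment of the flux. Our markings are symplectic immersions of a collar of $Y$, which we call {\it shells}. A symplectic homeomorphism takes a smooth shell to a nonsmooth one. By Theorem~\ref{thm:shell} the latter still contains a smooth copy of $Y$, unique up to rotation and a contractible choice. Hence shells, unlike frames, can be carried from one chart to another. In \S\ref{sec:bundles} we use them to reduce the structural group of the tangent microbundle to $U(2)$.

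\subsection{Further results and remarks}

In dimension four a reduction of the topological tangent bundle does not produce a smooth structure. But ours takes place in a smaller category, consisting of families of homeomorphisms that are locally limits of families of diffeomorphisms. We call these {\it approximable}: see Definition~\ref{def:app}. In \S\ref{sec:smooth} we show that smoothing theory does work in this category.

\begin{theorem}\label{thm:smooth}
Let $M$ be a closed $4$-manifold with an atlas whose transition functions are approximable. If its tangent microbundle is approximably isomorphic to a vector bundle $\xi$, then $M$ has a smooth structure whose tangent bundle is isomorphic to $\xi$.
\end{theorem}

\begin{rmk}\rm {\bf (Sources of the arguments.)}
Pulling a small homeomorphism back along an immersion is Kirby's torus trick~\cite{K}. Sullivan's version of it underlies \cite{CZ}, and our Lemma~\ref{le:cut} adapts the version of Edwards--Kirby~\cite{EK}. The proof of Theorem~\ref{thm:shell} uses the holomorphic spheres of Gromov~\cite{G1} and McDuff~\cite{M1} and the inflation of Lalonde--McDuff~\cite{LM}. Closely related calculations were made by Coffey~\cite{Co} for disc bundles and by Hind--Pinsonnault--Wu~\cite{HPW} for symplectizations of lens spaces. Lemma~\ref{le:stretch} follows Kister~\cite{Ki}. The use of the sphere at infinity in Proposition~\ref{prop:vert} comes from Farrell--Hsiang~\cite{FH}.
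\end{rmk}

\section{Embeddings of the prequantum bundle}\label{sec:shell}

This section contains the proof of Theorem~\ref{thm:shell}. Until Corollary~\ref{cor:Y}, all maps, forms and almost complex structures are $\Ga$-invariant and we omit the superscript $\Ga$. Here and later, spaces of germs are understood as Kan complexes: a compact family of germs has a common domain.

Let $X_{a,b}$ be the symplectic manifold obtained from $[a,b]\times P$ by collapsing the circle orbits in the boundary. It is an $S^2$-bundle over $\Si$. The two boundary components become sections $\Si_-,\Si_+$ with self-intersections $-k,k$ and areas $ka,kb$. Fix a compatible almost complex structure $J_0$ for which these sections and the fibers are holomorphic.

\begin{defn}
A closed symplectic $\Ga$-manifold $X$ has {\bf type $(a,b)$} if it is provided with a symplectic open embedding of a neighborhood of $\Si_-\cup\Si_+\subset X_{a,b}$, and $c_1(X)$ vanishes on $X\smallsetminus(\Si_-\cup\Si_+)$.
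\end{defn}

\begin{lemma}\label{le:ruled}
Let $X$ have type $(a,b)$. There is a class $A\in H_2(X)$ with $A\cdot\Si_\pm=1$ such that, for every compatible $J$, the $J$-holomorphic spheres in class $A$ are the fibers of a smooth fibration of $X$.
\end{lemma}

\begin{proof}
The class $c_1$ is dual to an integral combination of $\Si_-$ and $\Si_+$. By adjunction $c_1(\Si_-)=-2k$ and $c_1(\Si_+)=0$, so it is dual to $2\Si_-$. Thus $X$ is spin and $c_1\cdot[\om]>0$. By Liu~\cite{Liu} and Ohta--Ono~\cite{OO}, this inequality implies that $X$ is a blow up of $\C P^2$ or of an $S^2$-bundle with symplectic fibers. Being spin, $X$ is an $S^2$-bundle. Its base has genus $g$ because $c_1^2=8(1-g)$.

Let $A$ be the class of the fiber. Since $c_1(A)=2$ we have $A\cdot\Si_-=1$. The equations $\Si_+\cdot\Si_-=0$ and $\Si_+^2=k$ give $\Si_+=\pm(\Si_-+kA)$, and the sign is positive because $\Si_+$ has positive area. Finally $A$ generates $\pi_2(X)$, so there is no bubbling for any $J$. In this situation the $A$-spheres form a smooth fibration that depends continuously on $J$: see \cite{M1,We}.
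\end{proof}

A closed $2$-form on $X_{a,b}$ that is positive on the fibers is called a closed connection form. Let $\Pp$ be the space of such forms that are symplectic, cohomologous to $\om$, and positive on $\Si_\pm$.

\begin{lemma}\label{le:P}
$\Pp$ is weakly contractible.
\end{lemma}

\begin{proof}
The form $dr\wedge\al=\om-r\sigma$ is smooth on $X_{a,b}$, and its kernel $H$ is a plane field tangent to $\Si_\pm$. A $2$-form $\tau$ is positive on the fibers iff $\tau\wedge\sigma>0$, and is positive on $H$ iff $\tau\wedge dr\wedge\al>0$.

Given a compact family in $\Pp$, choose $\delta>0$ so that its members are positive on $H$ where $r\ge b-\delta$. Let $\beta(r)$ be a nondecreasing function that equals $a$ for $r\le b-\delta$ and equals $r$ near $b$. Put
$$
\rho:=d(\beta\al)=\beta'\,dr\wedge\al+\beta\sigma .
$$
This form is cohomologous to $\om$, since it has the same integrals over $\Si_\pm$. Further $\rho^2\ge0$, and $\tau\wedge\rho>0$ whenever $\tau$ lies on the segment from a member of the family to $\om$. Therefore $(\tau+t\rho)/(1+t)$ belongs to $\Pp$ for all $t\ge0$ if $\tau$ is an endpoint of such a segment, and for all large $t$ in any case. We contract the family by increasing $t$, moving $\tau$ to $\om$, and decreasing $t$ again.
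\end{proof}

Let $\Si'$ be either of the sections $\Si_\pm$. Denote by $\Nn$ the group of real linear automorphisms of its normal bundle that preserve the orientations of base and fiber.

\begin{lemma}\label{le:flux}
The inclusions $\Gg_\al\to\Gg\to\Nn$ are weak equivalences.
\end{lemma}

\begin{proof}
For the second, use Moser's theorem on $\Si$ and the polar decomposition. The first is the equivariant form of McDuff's result. Given a path $\beta_t$ of closed $1$-forms on $\Si$, define $v_t$ by $\iota_{v_t}\sigma=-\dot\beta_t$. The flow $u_t$ of the $(\al+\beta_t)$-horizontal lift of $v_t$ lies in $\Gg$ and satisfies $u_t^*(\al+\beta_t)=\al+\beta_0$. Hence \eqref{eq:flux} is a fibration onto a vector space, with fiber $\Gg_\al$.
\end{proof}

\begin{prop}\label{prop:S}
Let $X$ have type $(a,b)$, and let $\Ss(X)$ be the space of symplectomorphisms $X_{a,b}\to X$ that take $\Si_\pm$ to $\Si_\pm$.

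\NI{\rm (i)} The map $\Ss(X)\to\Nn$ given by the derivative along $\Si'$ is a weak equivalence.

\NI{\rm (ii)} The elements of $\Ss(X)$ that agree with the given embedding near $\Si'$ form a nonempty weakly contractible space.
\end{prop}

\begin{proof}
Let $\Dd$ be the space of diffeomorphisms $F:X_{a,b}\to X$ that take $\Si_\pm$ to $\Si_\pm$ and have $F^*\om\in\Pp$. The Moser isotopy of a path in $\Pp$ can be chosen to preserve $\Si_\pm$: add to the primitive the differential of a suitable function that vanishes on $\Si_\pm$. Thus $\Dd\to\Pp$ is a fibration, and $\Ss(X)\to\Dd$ is a weak equivalence by Lemma~\ref{le:P}.

Let $\Dd'$ be the space of pairs $(J,u)$, where $J$ is a compatible almost complex structure on $X$ that makes $\Si_\pm$ holomorphic, and $u\in\Nn$ is complex linear from $J_0$ to $J$. The choice of $J$ is contractible, so $\Dd'\to\Nn$ is a weak equivalence. By Lemma~\ref{le:ruled} and positivity of intersections, each $J$-holomorphic $A$-sphere meets each of $\Si_\pm$ once and transversally. An isomorphism of Riemann spheres is determined by the images of two points and its derivative at one of them. Hence there is a unique diffeomorphism $F:X_{a,b}\to X$ that is holomorphic on each fiber, takes $\Si_\pm$ to $\Si_\pm$ and induces $u$. It lies in $\Dd$. We now have maps
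$$
\Ss(X)\longrightarrow\Dd'\longrightarrow\Dd\longrightarrow\Nn,
$$
where the first is defined using $J=F_*J_0$. Both composites of two consecutive maps are weak equivalences. Therefore so is each map, which proves (i).

By the parametric symplectic neighborhood theorem and Lemma~\ref{le:flux}, the group of germs of symplectomorphisms along $\Si'$ is also weakly equivalent to $\Nn$. So (ii) follows once we know that restriction from $\Ss(X)$ to this group is a fibration. An isotopy of germs is generated by closed $1$-forms, each of which is the sum of an exact form and a pullback from $\Si$. We cut off the first term and extend the second as a pullback. The resulting isotopy of $X_{a,b}$ preserves both sections.
\end{proof}

\NI{\bf Proof of Theorem~\ref{thm:shell}.}
By the coisotropic neighborhood theorem we may replace $\Ee$ by the corresponding space of germs of symplectic embeddings along $\{1\}\times P$. Consider the restriction map
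$$
\Ss(X_{a,b})\to\Ee .
$$
Each $f\in\Ee$ has degree one and so induces an isomorphism on $H^1(P;\R)=H^1(\Si;\R)$. Hence isotopies extend as in the previous proof, and the map is a fibration.

The hypersurface $f(P)$ divides $X_{a,b}$ into two pieces. Since $f$ preserves orientation, the side $r<1$ of its collar lies in the piece that contains $\Si_-$. Collapse the circle orbits of $f(P)$ in each piece. Because $c_1$ vanishes on $(a,b)\times P$, we get manifolds of types $(a,1)$ and $(1,b)$. The fiber over $f$ is the product of the two spaces in Proposition~\ref{prop:S}(ii), where $\Si'$ is in each case the new section. It is therefore nonempty and weakly contractible. Thus $\Ss(X_{a,b})\simeq\Ee$. Finally $\Gg_\al\to\Ss(X_{a,b})$ is a weak equivalence by Lemma~\ref{le:flux} and Proposition~\ref{prop:S}(i).
\qed\medskip

From now on $\Si$ is the Klein quartic and $\Ga$ is its group of $168$ automorphisms, which has trivial center. Then $\Si/\Ga$ is the $(2,3,7)$ triangle orbifold, and
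$$
Y:=P/\Ga
$$
is an aspherical integral homology sphere~\cite{Mi}. The center of $G:=\pi_1(Y)$ is generated by the class $z$ of a free circle orbit, and $G/\langle z\rangle$ is the triangle group. We write $W_I:=I\times Y$, where $I=(a,b)$ with $0<a<1<b$, and identify $Y$ with $\{1\}\times Y$.

\begin{cor}\label{cor:Y}
The space of embeddings $f:Y\to W_I$ that are homotopic to the inclusion and satisfy $f^*\om=d\al$ is weakly equivalent to the $S^1$-orbit of the inclusion.
\end{cor}

\begin{proof}
Each such $f$ has a unique equivariant lift to $P$, so it suffices to see that $S^1\to\Gg^\Ga$ is a weak equivalence. The invariant gauge transformations retract to $S^1$, since $\Si/\Ga$ is simply connected. The triangle orbifold is rigid, so the centralizer of $\Ga$ in ${\rm Diff}^+(\Si)$ acts freely and transitively on the invariant complex structures. It is therefore contractible, as in \cite{EE}. By Moser's theorem so is the centralizer in ${\rm Symp}(\Si)$.
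\end{proof}

\section{Smoothing theory for approximable atlases}\label{sec:smooth}

We now prove Theorem~\ref{thm:smooth}. No symplectic geometry is used in this section.

\subsection{Approximable families}\label{ss:app}

All families of maps are continuous in the parameter. A {\it smooth family} is a family of smooth maps that is continuous in the $C^\infty$-topology. We often use the following consequence of degree theory. If open embeddings $f^n$ converge uniformly to an open embedding $f$, then each compact subset of the image of $f$ eventually lies in the image of $f^n$, and the inverses converge uniformly there. The same holds for compact families.

\begin{defn}\label{def:app}
A family $f_w:U\to V$, $w\in Z$, of maps between smooth $4$-manifolds is {\bf approximable} if each point of $Z\times U$ has a product neighborhood on which the $f_w$ are embeddings and $f$ is a uniform limit of smooth families of embeddings.
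\end{defn}

This property is preserved by composition, by taking local inverses, and by continuous change of parameter. A single map is called approximable if it is so as a constant family.

\begin{lemma}\label{le:global}
Let $U\subset\R^4$ be an open ball and $B\subset U$ a closed ball. Let $f_w:U\to\R^4$ be a family of embeddings over a finite simplicial complex $Z$ that is approximable over each simplex. If $Z$ collapses to $Z_0$, then any sequence of smooth families over $Z_0$ that converges to $f$ near $B$ extends to such a sequence over $Z$. If $Z$ is collapsible, such a sequence exists.
\end{lemma}

\begin{proof}
Fix a simplex and a point $w_0$ in it. Write a diffeomorphism $\gamma$ of $U$ that shrinks a neighborhood of $B$ into a tiny ball as a product $\gamma_1\cdots\gamma_m$ of diffeomorphisms with small supports. We may assume that, for $w$ near $w_0$, approximations to $f$ exist on the tiny ball and near each support. Then $f_w\gamma_i^{-1}f_w^{-1}$, extended by the identity, is a uniform limit of smooth families of diffeomorphisms of $\R^4$. Since
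$$
f_w=(f_w\gamma_m^{-1}f_w^{-1})\cdots(f_w\gamma_1^{-1}f_w^{-1})\,f_w\gamma,
$$
approximations exist near $B$ for these $w$. After barycentric subdivisions, which preserve collapses, they exist over every simplex.

Now suppose that we have approximations $\psi$ over a horn and $\phi$ over the simplex that fills it. If $q$ retracts the simplex to the horn, then $\phi_w\phi_{q(w)}^{-1}\psi_{q(w)}$ extends $\psi$ on a slightly smaller neighborhood of $B$. Finitely many such steps finish the proof.
\end{proof}

Since stars are collapsible, approximability may be tested simplex by simplex. The germs of approximable families $(\R^4,0)\to(\R^4,0)$ form a simplicial group $\Hh$, and the formal theory of bundles applies to it. {\it From now on microbundles have structural group $\Hh$.} Over finite complexes and their retracts they are classified by maps to $B\Hh$. A {\bf complex structure} on a microbundle is an isomorphism with a complex vector bundle. Up to concordance, it is a section of the pullback of the fibration $BU(2)\to B\Hh$.

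If $M$ has an atlas with approximable transition functions, its tangent microbundle $TM$ is of this kind. The fiber at $x$ is the germ $(M,x)$, and a chart $\chi$ gives the trivialization $v\mapsto\chi^{-1}(\chi(x)+v)$.

\subsection{Cutting off small isotopies}

Multiplying the generating vector field of a $C^0$-small isotopy by a bump function may destroy its smallness. The next lemma gets around this.

\begin{lemma}\label{le:cut}
Let $U$ be a neighborhood of a compact set $C$ in a smooth $4$-manifold $O$, and let $Z$ be a compact polyhedron. Let $f^n:U\to O$ be smooth families of embeddings over $Z\times[0,1]$ that equal the inclusion for $t=0$ and converge uniformly to the inclusion. Then for large $n$ there are smooth families $F^n$ of diffeomorphisms of $O$ that equal $\id$ for $t=0$, agree with $f^n$ on $C$, and converge uniformly to $\id$.
\end{lemma}

\begin{proof}
Take a handle decomposition of a neighborhood of $C$. We treat the handles in turn, each time replacing $f$ by $F^{-1}f$. So we may suppose that $f$ is defined near $B^j\times4B^l$, where $j+l=4$ and $l>0$, and is the identity over a fixed neighborhood of $\p B^j$. We need an $F$ that agrees with $f$ on $B^j\times\frac32B^l$ and is supported in a fixed compact subset of the interior of $B^j\times4B^l$. By a diagonal argument it suffices, given $\eps>0$, to make $F$ move points by less than $2\eps$ for all large $n$. The parameter in $Z$ is omitted.\smallskip

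\NI{\bf Step 1:} {\it Passing to a torus.}
Let $T=\R^l/10\Z^l$. As in \cite{K,EK}, choose a smooth immersion $T\smallsetminus\{*\}\to3B^l$ that is the identity on $2B^l$. Choose a smooth ball $D$ in ${\rm int}\,B^j\times(T\smallsetminus2B^l)$ whose interior contains the part of $B^j\times\{*\}$ that does not lie over the fixed neighborhood of $\p B^j$. For large $n$ the isotopy $f$ lifts through the immersion to an isotopy $\hat f$ of embeddings of $(B^j\times T)\smallsetminus{\rm int}\,D$, equal to the identity near $\p B^j\times T$. These lifts converge to the inclusion.

Extend $\hat f$ over $D$ by the ordinary isotopy extension theorem. We have no control inside $D$, except that $D$ stays in a small neighborhood of itself. So we conjugate by a diffeomorphism, independent of $n$ and supported in a fixed slightly larger ball, that shrinks $D$ to diameter less than $\eps/2$. Then $\hat f$ moves all points by less than $\eps$ for large $n$. Its lift $\tilde f$ to $B^j\times\R^l$ does the same, and agrees with $f$ on $B^j\times\frac32B^l$.\smallskip

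\NI{\bf Step 2:} {\it Cutting off gradually.}
Fix $n$. Because $\tilde f$ is periodic, for large $N$ the maps
$$
u_i=\tilde f_{it/N}\circ\tilde f_{(i-1)t/N}^{\,-1},\qquad 1\le i\le N,
$$
are uniformly as $C^1$-close to the identity as we please. Let $\beta_i$ be a bump function on $\R^l$, with gradient at most $2$, that equals $1$ on the ball of radius $R_i=10(N-i+1)$ and vanishes outside radius $R_i+1$. Then $u_i'=\id+\beta_i(u_i-\id)$ is a diffeomorphism. The composite $u_N'\cdots u_1'$ has compact support and equals $\tilde f_t$ on $B^j\times2B^l$. On any given point it acts as $\tilde f_{it/N}$ for some $i$, followed by at most one partial step. Hence it moves points by less than $2\eps$. Finally conjugate by a $1$-Lipschitz diffeomorphism $\R^l\to{\rm int}\,3B^l$ that is the identity on $2B^l$.
\end{proof}

Now let $s_n$ be a sequence of other smooth structures on the smooth manifold $O$. For compact $K\subset O$ we define two Kan complexes.
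\begin{itemize}
\item A point of $\Aa(K)$ is a sequence of smooth embeddings $\phi^n:(U,s_n)\to O$ of a neighborhood $U$ of $K$ that converges uniformly to the inclusion.
\item A point of $\Aa^*(K)$ is a sequence of smooth families of embeddings $\phi_x^n:(B(x,\eps),s_n)\to O$, for $x$ in a neighborhood $U$ of $K$, that converges uniformly to the inclusions.
\end{itemize}
Simplices are defined by adding a parameter. We identify two sequences if they agree for large $n$ after shrinking $U$ and $\eps$, both of which are independent of $n$.

\begin{lemma}\label{le:hp}
The natural map $\Aa(K)\to\Aa^*(K)$ is a weak equivalence.
\end{lemma}

\begin{proof}
For both functors, sections over two compact sets that agree on the intersection can be glued. For both, restriction to $K'\subset K$ is a fibration. In the case of $\Aa^*$ one cuts off the time parameter by a function of $x$. In the case of $\Aa$, let $\phi_t'$ be a homotopy over $K'$ that starts at the restriction of $\phi$. Apply Lemma~\ref{le:cut} to $\phi_t'(\phi_0')^{-1}$, with $C$ a neighborhood of $K'$, and take $F_t\phi$. The lemma holds when $K$ is a point, by contracting a neighborhood in the variable $x$.

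The rest is Gromov's argument for flexible sheaves~\cite[\S2.2.1]{G2}. Embed $O$ in a Euclidean space, and use induction on the number of coordinates that are nonconstant on $K$. Slice $K$ by one of these. A disc in $\Aa^*(K)$ with boundary in $\Aa(K)$ can be compressed into $\Aa$ over each slice, and hence over a slab around it. So divide $K$ into finitely many consecutive slabs, each with a compression. By the inductive hypothesis the two compressions over a common slice are homotopic. By the fibration property they can be made equal, and then they glue.
\end{proof}

\NI{\bf Proof of Theorem~\ref{thm:smooth}.}
We are given an approximable family of embeddings $e_x$ of a small disc in $\xi_x$ into $M$, with $e_x(0)=x$. Cover $M$ by closed coordinate balls $B_1,\dots,B_m$ and let $A=B_1\cup\dots\cup B_i$. We construct, by induction on $i$, smooth structures $s_n$ on a fixed neighborhood of $A$, together with $s_n$-smooth families of embeddings $g_x^n$ that converge to $e_x$ for $x$ near $A$. We shrink neighborhoods and discs finitely often, independently of $n$.

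Give a neighborhood of $B=B_{i+1}$ the smooth structure of its chart. By Lemma~\ref{le:global} there are families $\bar g_x^n\to e_x$, for $x$ near $B$, that are smooth for this structure. Then $\bar g_x^n(g_x^n)^{-1}$ is a point of $\Aa^*(A\cap B)$. By Lemma~\ref{le:hp} there is a homotopy $\phi^n_{x,t}$ from it to a point $\phi^n$ of $\Aa(A\cap B)$.

Edwards and Kirby~\cite[Theorem~5.1]{EK} show that embeddings that converge to the inclusion near a compact set eventually agree on that set with homeomorphisms that converge to the identity. So we may extend $\phi^n$ from a neighborhood of $A\cap B$ to homeomorphisms $\Phi^n\to\id$ of the chart. The pullback by $\Phi^n$ of the structure of the chart equals $s_n$ near $A\cap B$, and so extends $s_n$ to a neighborhood of $A\cup B$. Let $t(x)$ be a bump function with small support that equals $1$ near $A\cap B$. For $x$ near $B$, extend $g_x^n$ by $(\Phi^n)^{-1}\phi^n_{x,t(x)}g_x^n$. Where $t(x)=0$ this is to be read as $(\Phi^n)^{-1}\bar g_x^n$. This completes the induction.

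In the end $s_n$ is a smooth structure on $M$. The derivative of $g_x^n$ at $0$ identifies $\xi$ with the pullback of its tangent bundle by $x\mapsto g_x^n(0)$. For large $n$ this map is homotopic to the identity.
\qed

\section{Bundles of shells}\label{sec:bundles}

In \S\ref{ss:exist} we construct a bundle of shells over the complement of a ball in $M$. In \S\ref{ss:vert} we show that its vertical tangent microbundle is complex. The main theorems follow in \S\ref{ss:proofs}.

\subsection{Existence}\label{ss:exist}

Let $M$ be a closed topological symplectic $4$-manifold. Fix a finite atlas, allowing the charts $\chi$ to take values in arbitrary symplectic manifolds. After shrinking the charts, there is $\delta>0$ such that each transition function is a uniform limit of symplectic embeddings near every compact subset of its domain that has diameter less than $\delta$ in $M$. If $p:V\to M$ is a local homeomorphism and $\chi$ is defined near the closure of $p(V)$, we write $V_\chi$ for $V$ with the smooth symplectic structure pulled back by $\chi p$.

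\begin{defn}
A {\bf shell} is a local homeomorphism $p:V\to M$, with image of diameter less than $\delta$, such that for some $\chi$ and $I$ there is a homeomorphism $h:W_I\to V_\chi$ that on each relatively compact open set is a uniform limit of symplectic embeddings. The homotopy class of $h|_Y$ is part of the data. A {\bf $\chi$-core} is a smooth embedding $f:Y\to V_\chi$ in this class with $f^*\om=d\al$.
\end{defn}

\begin{lemma}\label{le:cores}
The condition on a shell holds for every chart $\chi$ defined near the closure of $p(V)$. For each such chart, the space of $\chi$-cores modulo $S^1$ is nonempty and weakly contractible.
\end{lemma}

\begin{proof}
Let $\psi^n$ be symplectic embeddings that converge to $\chi'\chi^{-1}$ on $\chi p(V)$. On a compact part of $V$ we can write $\psi^n\chi p=\chi'p\,\phi^n$ for large $n$, where $\phi^n$ converges to the inclusion. The maps $\phi^n$ are symplectic immersions from $V_\chi$ to $V_{\chi'}$. They are injective, because two points with the same image are close together and have the same image under $p$. This proves the first claim.

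Every compact subset of $V$ lies in the image of a symplectic embedding $W_{I'}\to V_\chi$ that is close to $h$, and is therefore a homotopy equivalence. So the second claim follows from Corollary~\ref{cor:Y}.
\end{proof}

\begin{defn}
A {\bf bundle of shells} is a fiber bundle $\pi:E\to K$ with fiber $\R\times Y$, together with a map $p:E\to M$ that makes each fiber $E_s$ a shell. We require that the bundle charts preserve the orientation and the given homotopy class, and that in these charts $p$ is an approximable family.

It is {\bf $\chi$-smooth} over $L\subset K$ if there $E=Q\times_{S^1}W_I$ for a principal circle bundle $Q$, and $\chi p$ is a smooth family of symplectic immersions.
\end{defn}

Note that $(\pi,p):E\to K\times M$ is a local homeomorphism, and that the transition functions of $E$ are approximable.

\begin{lemma}\label{le:stretch}
Let $c_s:\R\times Y\to\R\times Y$ be a compact approximable family of embeddings that preserve orientation, are homotopic to the identity, and contain $\{0\}\times Y$ in their images. For each compact set $C$ there is an approximable family of homeomorphisms that agrees with $c_s$ on $C$.
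\end{lemma}

\begin{proof}
The images contain $[-\eps,\eps]\times Y$ for some $\eps>0$, and $c_s$ takes all sufficiently negative levels into $\{r<0\}$. So there is a compactly supported diffeomorphism $\gamma$ of the $r$-coordinate with $c_s\gamma(C)\subset\{r<0\}$. Extend $\gamma_s=c_s\gamma c_s^{-1}$ by the identity. Take $R$ so large that these maps are supported in $\{r<R\}$. Let $\beta$ be a diffeomorphism of the $r$-coordinate that fixes $(-\infty,0]$ and takes $[0,\eps]$ onto $[0,R]$. Then $\gamma_s^{-1}\beta\gamma_sc_s$ agrees with $c_s$ on $C$. Its image contains $[0,R]\times Y$, as well as the part of the old image where $r\le0$.

Repeat this alternately at the two ends, with $R\to\infty$. At each stage enlarge $C$ to contain the preimages of the compact interval of levels already covered, and so that these sets exhaust $\R\times Y$. The sequence is eventually constant on compact sets, and its limit is the required family.
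\end{proof}

\begin{lemma}\label{le:change}
Let $E\to S$ be a bundle of shells over a compact polyhedron, and let $\chi$ be defined near the closure of $p(E)$. Then some open subset of $E\times[0,1]$ is a bundle of shells over $S\times[0,1]$ that equals $E$ over $S\times\{0\}$ and is $\chi$-smooth near $S\times\{1\}$.
\end{lemma}

\begin{proof}
Consider the space of pairs $(s,[f])$, where $[f]$ is an $S^1$-orbit of $\chi$-cores of $E_s$. We use the $C^0$-topology for $f$ and the $C^\infty$-topology for $\chi pf$. Since $(\pi,p)$ is a local homeomorphism, a compact family of cores can be moved to nearby fibers keeping $pf$ fixed. Thus the projection to $S$ is a Serre microfibration. Its fibers are weakly contractible by Lemma~\ref{le:cores}. Such a map is a Serre fibration by Weiss~\cite[Lemma~2.2]{W}, and so has a section. Applying the coisotropic neighborhood theorem to this section, we get a circle bundle $Q\to S$ and a fiberwise symplectic embedding
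$$
c:Q\times_{S^1}W_{(1-2\eps,1+2\eps)}\to E .
$$
Let $E_1$ be the image of the part where $|r-1|<\eps$, and put
$$
E'=\bigl(E\times[0,\tfrac12)\bigr)\cup\bigl(E_1\times[0,1]\bigr).
$$
Its fibers are shells, and $\eps$ may be as small as we like. It remains to find bundle charts.

Trivialize $E$ and $Q$ near $s_0\in S$. Choose a symplectic embedding $\phi:W_{I'}\to E_{s_0}$ as in Lemma~\ref{le:cores}, whose image is relatively compact and contains both the closed $\eps$-collar and the level $\{0\}\times Y$ of the bundle chart. Move $\phi$ to the nearby fibers keeping $p\phi$ fixed. By Corollary~\ref{cor:Y} the core is smoothly isotopic in $\phi(W_{I'})$ to $\phi(Y)$. Hence, by isotopy extension and uniqueness of collars, the closed $\eps$-collars extend for $s$ near $s_0$ to a smooth family of diffeomorphisms from $\R\times Y$ onto the images of $\phi$. By Lemma~\ref{le:stretch} they also extend to an approximable family of homeomorphisms $\R\times Y\to E_s$. In this trivialization $E'$ is the product of $Y$, a neighborhood of $s_0$, and the set
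$$
\bigl(\R\times[0,\tfrac12)\bigr)\cup\bigl((1-\eps,1+\eps)\times[0,1]\bigr).
$$
The last factor is diffeomorphic over $[0,1]$ to $\R\times[0,1]$.
\end{proof}

We next need Gromov's local $h$-principle for isosymplectic immersions near a submanifold of positive codimension: see \cite[\S3.4.2]{G2} or \cite[\S16.4]{EM}. In the present case it says the following.
\begin{quote}{\it
If $U$ is an open ball in $\R^4$, the derivative gives a weak equivalence from the space of germs along $Y$ of symplectic immersions $W_I\to U$ to the space of symplectic bundle maps $TW_I|_Y\to TU$.}
\end{quote}
The Reeb field and the tautological section of $\ker\al$ give a unitary framing of $TW_I$. Hence the second space is equivalent to $\Map(Y,U(2))$. The circle action fixes the first vector of this framing and rotates the second with weight $\pm1$.

Fix a closed coordinate ball $B\subset M$ with center $m$, and put $M_0=M\smallsetminus{\rm int}\,B$.

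\begin{prop}\label{prop:exist}
There is a bundle of shells $E\to M_0$ for which $p$ is as close as we please to $\pi$.
\end{prop}

\begin{proof}
By a {\it direction field} in a microbundle we mean a section of the associated $S^3$-fibration. Since $M\smallsetminus\{m\}$ has no cohomology above degree $3$, it has a direction field $\nu$ in $TM$.

The vertical microbundle $T^vE\cong p^*TM$ of a bundle of shells has a canonical direction field $\zeta$. Indeed, it is represented by the $\R^4$-bundle whose fiber at $y\in E_s$ is the based universal cover $(\widetilde E_s,\tilde y)$, and $z\tilde y$ is a second section disjoint from $\tilde y$. This field is natural under inclusions of shells. Where $E$ is smooth, the circle action provides a homotopy from $\zeta$ to the Reeb direction.

Let $q:K\to M_0$ be a retraction from a finite simplicial complex. After subdividing $K$ finely, we can choose for each simplex $\Delta$ a small Darboux ball $U_\Delta\subset M\smallsetminus\{m\}$, with closure in a chart $\chi_\Delta$, that contains $q(\Delta)$ and the balls of all faces of $\Delta$. We construct over the successive skeleta of $K$ a bundle of shells with $p(E|_\Delta)\subset U_\Delta$, together with a homotopy from $\zeta$ to $p^*\nu$. Its restriction to $M_0$ is the required bundle.

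Let $\Ii$ be the space of pairs consisting of a germ $f$ along $Y$ of a symplectic immersion into $U_\Delta$, and a homotopy from the Reeb direction to $f^*\nu$. By the $h$-principle, $\Ii$ is equivalent to the homotopy fiber over the constant map of
$$
\Map(Y,U(2))\to\Map(Y,S^3),
$$
where we take the first column. The determinant identifies this fiber with $\Map(Y,S^1)$, which is equivalent to $S^1$ since $H^1(Y;\Z)=0$. Each orbit of the circle action on $\Ii$ maps to this circle with degree $\pm1$. Therefore the homotopy quotient $\Ii/\!\!/S^1$ is nonempty and weakly contractible.

Suppose that $E$ has been constructed over $\p\Delta$. By Lemma~\ref{le:change} it extends over a collar of $\p\Delta$ so as to be $\chi_\Delta$-smooth on the inner boundary. The homotopy of direction fields extends by restriction. Over the inner boundary we now have a circle bundle $Q$ and an equivariant map $Q\to\Ii$. Since $\Ii/\!\!/S^1$ is weakly contractible, both extend over the inner simplex. The resulting germs are defined on a common collar of $Y$, and we take the $\eps$ in Lemma~\ref{le:change} smaller than its width. This extends $E$ and the homotopy over $\Delta$.
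\end{proof}

\subsection{The vertical tangent microbundle}\label{ss:vert}

A chart $\chi$ determines a complex structure on $TM$ over its domain, up to a contractible choice of compatible almost complex structure and exponential map.

\begin{prop}\label{prop:vert}
Let $(K,L)$ be $(M_0,\p M_0)$ or $(M_0\times[-1,1],M_0\times\{\pm1\})$. Let $E\to K$ be a bundle of shells that near each component of $L$ is $\chi$-smooth for some $\chi$. Then there are a circle bundle $Q\to K$, a fiber homotopy equivalence
$$
j:N:=Q\times_{S^1}Y\to E,
$$
and a complex structure on $(pj)^*TM$ that over $L$ is the one determined by the charts $\chi$.
\end{prop}

\begin{proof}
By Gottlieb~\cite{Go}, the identity component of the space of self equivalences of an aspherical complex is aspherical, and its fundamental group is the center. For $Y$ it is therefore equivalent to $S^1$. Hence $Q$ and $j$ exist, extending those given near $L$. Put $E_0=\R\times N$, so that $E_0=E$ near $L$. Its vertical tangent bundle is a complex vector bundle, because $S^1$ acts symplectically on $W_I\cong\R\times Y$. We shall deform both $j^*T^vE$ and $T^vE_0|_N$ to one and the same microbundle.\smallskip

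\NI{\bf Step 1:} {\it The transition functions.}
Represent $j^*T^vE$ by the bundle of based universal covers, with fiber $\R\times\widetilde Y$. Choose a finite atlas for it, using the standard charts near $L$, and shrink it so that the transition functions $f_{ab}$ extend to the closures of their domains. They are lifts of homeomorphisms that are homotopic to the identity. So locally $f_{ab}=g_{ab}\,k_{ab}$, where $g_{ab}\in G$ and $k_{ab}$ commutes with $G$. The classes of the $g_{ab}$ in $G/\langle z\rangle$ form a locally constant cocycle. It defines the covering space whose fiber at $y$ is the set of isomorphisms $G\to\pi_1(E_s,y)$ in the given conjugacy class. In particular it is the same for $E$ as for $E_0$.

In the disc model $\widetilde Y=\HH^2\times\R$, and $g\in G$ acts by
$$
(w,\theta)\mapsto\bigl(gw,\ \theta+\arg g'(w)\bigr)
$$
for a suitable branch of the argument. The oscillation of $\arg g'$ is less than $2\pi$. Give $\widetilde Y$ the product metric. Then $g$ is at bounded distance from the isometry $(w,\theta)\mapsto(gw,\theta)$, and increases distances by at most $2\pi$. Since $Y$ is compact, it follows that there is a continuous function $D(r)$ such that all the $k_{ab}$ change the $\widetilde Y$-coordinate of a point at level $r$ by at most $D(r)$.\smallskip

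\NI{\bf Step 2:} {\it Coordinates in which the $k_{ab}$ are sublinear.}
Choose a diffeomorphism $\rho$ of $\R$ that grows so slowly that the $k_{ab}$ change $\rho(r)$ by a bounded amount. Then choose a smooth, concave, increasing and unbounded function $\lambda$ on $[0,\infty)$, equal to the identity near $0$, such that $\lambda(D(r))=o(|\rho(r)|)$ as $|r|\to\infty$. Identify $\widetilde Y$ with $\R^3$ by the inverse of the exponential map at a point; this does not increase distances. Define a diffeomorphism
$$
\R\times\widetilde Y\to\R^4,\qquad(r,v)\mapsto\bigl(\rho(r),\Lambda(v)\bigr),\qquad\Lambda(v)=\lambda(|v|)\frac v{|v|}.
$$
If $|v-v'|\le D$ and $|v'|\le|v|$, concavity gives
$$
|\Lambda(v)-\Lambda(v')|\le\lambda(D)+\lambda(|v|)\min\bigl(2,2D/|v|\bigr)\le3\lambda(D).
$$
So in these coordinates $k_{ab}(x)=x+o(|x|)$, uniformly in the parameter. An element $g\in G$ fixes $r$, changes $|v|$ by a bounded amount, and extends to the visual sphere of $\widetilde Y$. Therefore
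\begin{equation}\label{eq:cone}
f_{ab}(x)=\hat g_{ab}(x)+o(|x|),
\end{equation}
where $\hat g$ is the product of the identity on $\R$ with the cone on this action on the sphere. Note that $\hat g$ depends only on the class of $g$ in $G/\langle z\rangle$.\smallskip

\NI{\bf Step 3:} {\it Rescaling.}
Put $f_{ab}^t(x)=t\,f_{ab}(x/t)$ for $0<t\le1$ and $f_{ab}^0=\hat g_{ab}$. By \eqref{eq:cone} this is a continuous cocycle over $N\times[0,1]$. Multiplying the base point section by $t$ gives a section of the corresponding bundle.

We claim that the cocycle is approximable, also at $t=0$. Locally $f_{ab}$ depends only on $s\in K$. Let $s$ range over a closed coordinate ball or half ball, and $x$ over a ball of radius $R$. Given $\eta>0$, choose $t_0>0$ so that $f_{ab}^t$ is within $\eta$ of $f_{ab}^{t_0}$ for $t\le t_0$. By Lemma~\ref{le:global} there is a smooth family $\phi$ within $\eta$ of $f_{ab}$ on the ball of radius $R/t_0$. Then its rescalings $\phi^{\max(t,t_0)}$ form a smooth family within $2\eta$ of $f_{ab}^t$. This proves the claim.

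Thus $j^*T^vE$ is concordant, as a microbundle with group $\Hh$, to the one defined by $\hat g_{ab}$. The same construction, with the same $\rho$ and $\lambda$, applies to $E_0$. Over $L$ the two concordances coincide, and so cancel when we run one after the reverse of the other. We obtain an isomorphism $T^vE_0|_N\cong j^*T^vE\cong(pj)^*TM$ that over $L$ is given by $p$. Since $\chi p$ is smooth and symplectic there, the result follows.
\end{proof}

\subsection{Proofs of the main results}\label{ss:proofs}

It remains to descend from $N$ to $M_0$. This is why we chose $Y$ to be a homology sphere.

\begin{lemma}\label{le:plus}
Let $\Xx\to M_0$ be a fibration, let $\pi:N=Q\times_{S^1}Y\to M_0$, and let $\ell:N\to\Xx$ be a map over $M_0$ that is null homotopic as a map of fibers. Then $\Xx$ has a section $\bar\ell$ with the following property. If over $L=\p M_0$ or $L=M_0$ the map $\ell$ is fiberwise homotopic to $\ell_0\pi$ for a section $\ell_0$, then $\bar\ell$ is homotopic to $\ell_0$ over $L$.
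\end{lemma}

\begin{proof}
The plus construction $Y^+$ is a simply connected homology sphere, so $Y^+\simeq S^3$. For every space $F$ the map $\Map(Y^+,F)\to\Map(Y,F)$ is a weak equivalence onto the components of maps that are trivial on $\pi_1$; see \cite{B} for this construction and its fiberwise version $N\to N^+$. Hence $\ell$ factors up to fiberwise homotopy through a map $\ell^+:N^+\to\Xx$, and over $L$ this factorization is unique up to fiberwise homotopy. Since $M_0$ has no cohomology above degree $3$, the $S^3$-fibration $N^+\to M_0$ has a section. Let $\bar\ell$ be its composite with $\ell^+$.
\end{proof}

We apply this to the pullback $\Xx\to M$ of $BU(2)\to B\Hh$ by the classifying map of $TM$. Write $\ell_\chi$ for the section determined by a chart $\chi$.\medskip

\NI{\bf Proof of Theorem~\ref{thm:main}.}
Let $\chi$ be the chart that contains $B$. Take the bundle of Proposition~\ref{prop:exist}, and use Lemma~\ref{le:change} in a collar to make it $\chi$-smooth near $\p M_0$. We may assume that $p$ is homotopic to $\pi$ by a homotopy that over $\p M_0$ stays in the domain of $\chi$. Then Proposition~\ref{prop:vert} gives a map $\ell:N\to\Xx$ over $M_0$ that over $\p M_0$ is homotopic to $\ell_\chi\pi$. In particular $\ell$ is null homotopic on one fiber, and hence on all. By Lemma~\ref{le:plus} there is a section of $\Xx$ over $M_0$ that equals $\ell_\chi$ on the boundary. Extend it over $B$ by $\ell_\chi$. Thus $TM$ is approximably isomorphic to a complex vector bundle, and Theorem~\ref{thm:smooth} applies.
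\qed\medskip

\NI{\bf Proof of Theorem~\ref{thm:uniq}.}
Give $M=X$ an atlas that contains the two global charts $\chi=\id$ and $\chi'=h$. Choose $B$ to be a smooth closed ball inside the given open one. Apply Lemma~\ref{le:change} to the bundle of Proposition~\ref{prop:exist}, once with each chart. This gives a bundle of shells over $M_0\times[-1,1]$ that is $\chi$-smooth at one end and $\chi'$-smooth at the other. By Proposition~\ref{prop:vert}, $\ell_\chi\pi$ and $\ell_{\chi'}\pi$ are fiberwise homotopic. So $\ell_\chi\simeq\ell_{\chi'}$ over $M_0$ by Lemma~\ref{le:plus}.

This means that there are a complex vector bundle $\xi\to M_0$ and an approximable family of germs $e_{x,t}:(\xi_x,0)\to(M,x)$ such that $e_{x,0}$ and $e_{x,1}$ are exponential maps for $X$ and $X'$ respectively. In particular $c_1(X)=h^*c_1(X')$ on $M_0$, and hence on $M$.

Since $M_0\times[0,1]$ collapses to $M_0\times\{1\}$, the extension formula in the proof of Lemma~\ref{le:global} gives $X'$-smooth families $g^n_{x,t}\to e_{x,t}$ with $g^n_{x,1}=e_{x,1}$. Now use Lemma~\ref{le:hp}, where $O$ has the smooth structure of $X'$ and each $s_n$ is that of $X$. The families $g^n_{x,0}\,e_{x,0}^{-1}$ define a point of $\Aa^*(K)$ for every compact $K\subset{\rm int}\,M_0$. Hence $\Aa(K)$ is nonempty, which says that $h$ is a uniform limit of smooth embeddings near $K$.

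Finally take $K$ to be the complement of a smooth open ball slightly larger than $B$. For a close enough approximation, the closure of the complement of the image of $K$ is a compact smooth manifold that is bounded by $S^3$ and lies in a topological chart. It is a topological ball by the topological Schoenflies theorem. Hence $X'\cong X\#S$.
\qed

\section{Further considerations}

We end with two questions that our arguments leave open. The maps constructed in \S\ref{sec:smooth} are not symplectic, and so Theorem~\ref{thm:main} produces no closed $2$-form.

\begin{question}
Is every closed topological symplectic $4$-manifold homeomorphic to a smooth symplectic manifold? For example, does $S^1\times S^3$ have a topological symplectic structure?
\end{question}

The ball in Theorem~\ref{thm:uniq} is removed in order to find the direction field $\nu$ and the section of $N^+$. In Theorem~\ref{thm:main} this costs nothing, because the ball lies in a single chart. In Theorem~\ref{thm:uniq} there are two charts to compare over it.

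\begin{question}
Is every symplectic homeomorphism between closed symplectic $4$-manifolds a uniform limit of diffeomorphisms?
\end{question}

\end{document}
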